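\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\Pl}{\textup{Pl}}
\newcommand{\emb}{\textup{emb}}
\newcommand{\imm}{\textup{imm}}
\newcommand{\loc}{\textup{loc}}
\newcommand{\op}{\textup{op}}
\newcommand{\id}{\textup{id}}
\newcommand{\holim}{\textup{holim}}
\newcommand{\EMBED}{\textup{EMBED}}
\newcommand{\HT}{\textup{H10}(\Q)}

\begin{document}

\title[Occupants, embeddings and Hilbert's tenth problem]{Occupants, embeddings of
simplicial complexes and Hilbert's tenth problem}
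\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite simplicial complex of dimension at most $\kappa$ and let
$m\geq\kappa+3$. In the metastable range it can be decided whether $K$ embeds in $\R^m$.
We show that for every other pair $(\kappa,m)$ this problem is equivalent to Hilbert's
tenth problem over $\Q$, by polynomial time reductions in both directions. An occupant
formula for complements turns the embedding problem into homotopy theory, and the
formality of the little disks operad is used to clear denominators.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a finite simplicial complex of dimension at most $\kappa$ and let
$m\geq\kappa+3$. We ask how hard it is to decide whether $K$ has a piecewise linear (PL)
embedding in $\R^m$. For fixed $\kappa$ and $m$, this problem is called
$\EMBED(\kappa,m)$. In this codimension a complex which embeds topologically also
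embeds piecewise linearly \cite{Bry}.

In the metastable range $2m\geq 3\kappa+3$ the answer is known. By the Haefliger--Weber
theorem \cite{We}, $K$ embeds if and only if its deleted product has an equivariant map
to $S^{m-1}$, and this can be tested in polynomial time \cite{CKV}. Outside that range
the criterion is incomplete \cite{SS}. Matou\v{s}ek, Tancer and Wagner \cite{MTW} showed
that the problem is then NP-hard, and left its decidability open. Let $\HT$ be the
problem of deciding whether a polynomial with integer coefficients has a rational zero.
We prove:

\begin{thm}\label{main}
Let $m-\kappa\geq3$ and $2m<3\kappa+3$. Then each of $\EMBED(\kappa,m)$ and $\HT$ has a
polynomial time many-one reduction to the other. In particular, $\EMBED(\kappa,m)$ is
decidable if and only if $\HT$ is decidable.
\end{thm}

Thus all the non-metastable embedding problems in codimension at least three are one and
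the same problem. Each reduces, for example, to that for $4$-complexes in $\R^7$. The
theorem makes no assumption about $\HT$ and does not decide it.

Filakovsk\'y, Wagner and Zhechev \cite{FWZ} announced that embeddability is undecidable
in almost all of this range, by a reduction from equations over $\Z$. Their argument
needs a certain linking number to be $\pm1$, whereas it is only known to be odd. This
gap, and its relation to equations with rational unknowns, were pointed out by Skopenkov
\cite{Sk}; see also \cite{KS}. Our reduction from $\HT$ to $\EMBED(\kappa,m)$ adapts the
ideas of \cite{FWZ} and \cite{CKMVW}. The main work lies in the opposite direction. It
shows that in codimension at least three \emph{no} construction can prove the announced
statement without proving that $\HT$ is undecidable. (For smooth embeddings of manifolds
with boundary, undecidability was proved in \cite{MW}.) That direction follows from a
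statement about denominators. For a finite set $\Pi$ of primes, let $\Z_{(\Pi)}$ be the
ring of rationals with denominators prime to $\Pi$.

\begin{thm}\label{equations}
Fix $m\geq5$ and $\kappa\leq m-3$. There are a finite set $\Pi$ of primes and a
polynomial time procedure which assigns to $K$ a system $\Sigma_K$ of polynomial
equations such that the following are equivalent:
\begin{enumerate}
\item $K$ embeds in $\R^m$;
\item $\Sigma_K$ has a solution in $\Z$;
\item $\Sigma_K$ has a solution in $\Z_{(\Pi)}$.
\end{enumerate}
\end{thm}

The procedure uses a finite list of polynomials which depends only on $(\kappa,m)$. We
prove that this list exists but do not compute it.

The starting point is Tillmann's theorem \cite{T1} that the complement of a complex of
codimension at least three can be recovered from the complements of its finite subsets,
the sets of occupants. We use a local form of it to show that $K$ embeds as soon as its
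finite subsets can be placed in $\R^m$ continuously (Theorem \ref{criterion}). Criteria
of this kind are suggested by \cite{GKW}, \cite{AK} and \cite[Conj.~1.10]{Me}. The proof
also uses multiple disjunction \cite{GK} and Kirby's torus trick. The idea of applying
the torus trick to configurations is due to Boavida de Brito and Weiss \cite{BW2}, who
treat embeddings of manifolds. The equations come from Ekedahl's polynomial models of
homotopy types \cite{Ek}. Denominators are cleared by means of positive weights, in the
spirit of \cite{BMSS}.

\medskip
\textbf{Outline:} Section \ref{back} introduces placements. Section \ref{calc} develops
the manifold calculus that we need and the local occupant formula. Section \ref{crit}
proves the embedding criterion. Theorem \ref{equations} is proved in Section \ref{eqs}
and Theorem \ref{main} in Section \ref{hard}.

\medskip
\textbf{Notation:} The interior of a simplex $\tau$ is $\op(\tau)$. Smooth manifolds
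have no boundary, and PL notions in them refer to Whitehead triangulations. Distances in
euclidean spaces are taken in the maximum norm. Homotopy pullbacks are written
$\times^h$.

\section{Background}\label{back}

\subsection{Placements}

\begin{defi}
A \emph{family} is a map $X\to B$ of finite-dimensional compact metrizable spaces whose
fibers $X_b$ have bounded finite cardinality. A \emph{placement} of it in a manifold $M$
is a continuous map $X\to M$ which is injective on each fiber. The placements form a
space $\Pl(X,M)$.
\end{defi}

\begin{defi}
Let $W_n(K)$ be the set of functions $w:K\to[0,1]$ with at most $n$ nonzero values. It is
topologized as a quotient of $(K\times[0,1])^n$, a tuple $(x_i,t_i)$ giving
$w(x)=\max\{t_i\mid x_i=x\}$. We call $w$ a \emph{configuration}, and the points $x$ with
$w(x)=1$ its \emph{occupants}. The pairs $(w,x)$ with $x$ an occupant of $w$ form a
family $X_n(K)\to W_n(K)$. Its placements are the \emph{$n$-placements} of $K$, and we
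put $P_n(K,M)=\Pl(X_n(K),M)$.
\end{defi}

So an $n$-placement gives distinct places $\phi(w,x)$ to the occupants of $w$, and the
place of $x$ may depend on all of $w$. An embedding $g$ is the $n$-placement
$\phi(w,x)=g(x)$. We write $w\vee w'$ for the maximum of two configurations.
Configurations are pushed forward along maps by taking maxima over fibers. If
$|S|\leq n$, then $W_n(S)=[0,1]^S$, and raising all weights to $1$ shows that
$P_n(S,M)\simeq\emb(S,M)$.

The space $W_n(K)$ is compact semialgebraic \cite{Bru}. It can therefore be triangulated
so that $X_n(K)$ is a finite complex of cells, each of which maps homeomorphically onto a
simplex of $W_n(K)$ and into a simplex of $K$.

Let $w$ be a configuration in a euclidean space which has an occupant and whose support
has diameter at most a fixed number $\Lambda$. Its \emph{center} $\mu(w)$ has coordinates
$\max_y\big(y_i-\Lambda(1-w(y))\big)$, where $y$ runs through the support. The center is
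continuous in $w$, commutes with translations, and lies in the smallest box containing
the support.

\subsection{Extension of placements}

We recall Michael's selection theorem \cite[Thm.~1.2]{Mi}. Let $B$ be metrizable of
dimension at most $q+1$. Let $b\mapsto\cE_b$ be a lower semicontinuous family of nonempty
closed subsets of a completely metrizable space, which are $q$-connected and equi-locally
$q$-connected. Then every continuous selection over a closed subset of $B$ extends over
$B$.

\begin{lem}\label{fibration}
For a closed subset $X'\subset X$, the restriction $\Pl(X,M)\to\Pl(X',M)$ is a Serre
fibration.
\end{lem}
\begin{proof}
After replacing $B$ by $B\times D^i$, it suffices to cover a homotopy $\phi_s$ of
placements of $X'$ by isotopies of $M$ which depend continuously on $b\in B$. In the
Polish group of isotopies of $M$, let $\cE_b$ consist of those which cover $\phi_s$ on
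$X'_b$. This is a nonempty closed coset. The formula $s\mapsto g_sg_{us}^{-1}h_{us}$, for
$u\in[0,1]$, joins $g$ to $h$ inside their coset, and is constant in $u$ if $g=h$. So the
$\cE_b$ are contractible and equi-locally contractible.

Let $g\in\cE_{b_0}$. For $b$ near $b_0$, the isotopy $g_s^{-1}\phi_s$ of $X'_b$ stays in
small disjoint balls about the points of $\phi_0(X'_{b_0})$. It extends to an isotopy $h$
supported in these balls, and $gh\in\cE_b$ is close to $g$. This is lower semicontinuity,
and Michael's theorem applies.
\end{proof}

\begin{lem}\label{layers}
\textup{(a)} If $\dim K\leq m-3$ and $n\geq m$, then $P_n(K,\R^m)\to P_{n-1}(K,\R^m)$ is
onto. \textup{(b)} If $a\leq m-3$, then $P_n([-1,1]^a,\R^m)$ is path connected for all $n$.
\end{lem}
\begin{proof}
Let $R$ be a compact set of subsets of $K$ with at most $j$ points, in the Hausdorff
metric. Suppose that $(j-1)$-placements $\phi_t$ are given, with $t$ in a compact
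polyhedron $D$. For $b=(t,S)\in D\times R$, let $\cE_b$ be the space of placements over
$W_j(S)$ which agree with $\phi_t$ where that is defined. We topologize $\coprod\cE_b$ by
the distance in $D\times R$ and the Hausdorff distance of graphs. It is a $G_\delta$ in a
complete space, and its selections are the continuous extensions of $\phi$ over $R$. We
claim that Michael's hypotheses hold with $q=(j-1)(m-2)$.

If $|S|<j$, then $\cE_b$ is a point. If $|S|=j$, then by Lemma \ref{fibration} it is a
homotopy fiber of
\[
\emb(S,\R^m)\to\holim_{S'\subsetneq S}\,\emb(S',\R^m).
\]
Forgetting one point of $S$ is a fibration, and the fibers form a strongly cocartesian
$(j-1)$-cube of $(m-1)$-connected maps. By the Blakers--Massey theorem
\cite[Thm.~2.3]{G}, $\cE_b$ is $q$-connected.

Now let $\psi\in\cE_{b_0}$ with $b_0=(t_0,S_0)$. For $b=(t,S)$ near $b_0$ there is a
nearest point map $\pi:S\to S_0$. The conditions
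$|\psi'(w,x)-\psi(\pi_*w,\pi x)|<\epsilon$ on $\psi'\in\cE_b$ define a basis of
neighborhoods of $\psi$. Let $\epsilon$ be small and then $b$ close to $b_0$. Subtracting
$\psi(\pi_*w,\pi x)$ identifies such a subset of $\cE_b$ with an extension space of the
same kind, where the target is $S_0\times(-\epsilon,\epsilon)^m$ and $x$ goes to the
component $\pi x$. It is $q$-connected by the same argument. This gives lower
semicontinuity and equi-local connectivity, and proves the claim.

For (a), take $j=n$, let $D$ be a point and let $R$ consist of all subsets. Then
$\dim R\leq n(m-3)\leq q+1$.

For (b), first scale the source by $1/2$ and then translate each configuration by
$-\mu(w)$. This deforms any placement to one which is invariant under translations and is
defined for all supports of diameter at most $2$. Two invariant placements are joined by
induction on $j$. Take $D=[0,1]$, and let $R$ consist of the sets of diameter at most $2$
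whose coordinatewise maximum is $0$. Then $\dim(D\times R)\leq1+(j-1)a\leq q+1$. We
extend over $D\times R$ relative to the two ends, and then by invariance.
\end{proof}

\section{Manifold calculus for subcomplexes}\label{calc}

\subsection{A comparison lemma}

We need a variant of the calculus in \cite{T2} which does not assume isotopy invariance.
By a subpolyhedron we mean here a subcomplex of an iterated barycentric subdivision of
$K$. Let $F$ be a contravariant functor from subpolyhedra to spaces.

\begin{defi}
The functor $F$ is \emph{$(n,q)$-excisive} if for every subcomplex $L$ of such a
subdivision, with maximal simplices $\tau_1,\dots,\tau_j$ and $j>n$, the cube
$J\mapsto F(L\setminus\bigcup_{i\in J}\op(\tau_i))$ is $q$-cartesian.
\end{defi}

\begin{lem}\label{compare}
Let $F\to G$ be a natural transformation, where $F$ is $(n,q)$-excisive with $q\geq0$ and
$G$ is $(n,\infty)$-excisive. Suppose that for every $L$ and every $S\subset L$ with
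$|S|\leq n$, it induces a weak equivalence of the homotopy colimits over the
neighborhoods of $S$ in $L$. Then $F(K)\to G(K)$ is $q$-connected.
\end{lem}
\begin{proof}
Fix a point of $G(K)$ and let $\Phi(L)$ be the resulting homotopy fiber of
$F(L)\to G(L)$. The functor $\Phi$ is $(n,q)$-excisive. For a given subdivision, let
$\mathcal L$ be the poset of subcomplexes which lie in a union of at most $n$ simplices.
The length of its chains is bounded independently of the subdivision. A subcomplex
outside $\mathcal L$ has more than $n$ maximal simplices, and its punctured cube is
cofinal among its proper subcomplexes. Adding these subcomplexes one at a time, we see
that $\Phi(K)\to\holim_{\mathcal L}\Phi$ is $q$-connected.

A finer subdivision gives a poset $\mathcal L'$ and a carrier map
$\mathcal L'\to\mathcal L$. It is enough to show that every map
$S^i\to\holim_{\mathcal L}\Phi$, with $i\geq-1$, extends over $D^{i+1}$ after pulling back
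to some $\mathcal L'$. Suppose that the extension is given over the $(p-1)$-skeleton of
the nerve. The obstruction on a chain $L_0\subset\dots\subset L_p$ is a map
$S^{i+p}\to\Phi(L_0)$. By hypothesis it becomes nullhomotopic near each $S\subset L_0$
with $|S|\leq n$. By compactness of $L_0^n$, it does so on the $\epsilon$-neighborhood of
each such $S$, for some $\epsilon>0$. There are finitely many chains. So all the
obstructions vanish after pulling back to a subdivision of small enough mesh. The
induction on $p$ ends because the dimension of the nerve is bounded.
\end{proof}

\subsection{Occupants in an open set}

Let $E=[-1,1]^a\subset\R^a\subset\R^m$ with $a\leq m-3$. For an open set
$U\subset\R^m$ and $L\subset E$, let $O_r(L,U)$ be the space of maps $y:W_r(L)\to U$ such
that $y(z)$ is never an occupant of $z$. The next lemma is a version of the main theorem
of \cite{T1} in which $E$ need not be contained in $U$.

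\begin{lem}\label{occupants}
The inclusion of the constant maps, $U\setminus E\to O_r(E,U)$, is $(r+2)$-connected.
\end{lem}
\begin{proof}
We apply Lemma \ref{compare} to $F(L)=U\setminus L$ and $G(L)=O_r(L,U)$. The $j$-cubes of
$F$ are strongly cocartesian and their edges are $2$-connected. By Blakers--Massey they
are $(j+1)$-cartesian. If $j>r$, then every configuration in $L$ misses some
$\op(\tau_i)$. So the cubes of $G$ are strict limit cubes. They are also homotopy limit
cubes, since $G$ consists of maps satisfying an open condition, and restriction of such
maps to closed subsets is a fibration. Again by openness, the homotopy colimits at $S$ are
$F(S)$ and $G(S)$. These agree, as one sees by raising all weights to $1$.
\end{proof}

\begin{lem}\label{pushoff}
Let $Y=E\times cL$ have dimension at most $m-3$, where $cL$ is a compact cone, and
identify $E$ with $E\times\{\textup{apex}\}$. Let $n\geq m$. Every $n$-placement of $Y$ in
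$\R^m$ is homotopic to one with $\phi(w,x)=x$ for $x\in E$ and $\phi(w,x)\notin E$ for
$x\notin E$.
\end{lem}
\begin{proof}
Let $r\geq\dim W_n(Y)$. By Lemma \ref{layers}(a), $\phi$ extends to an
$(n+r)$-placement. For the occupants in $E$, we push the configuration along the
deformation retraction of $Y$ onto $E$ and then apply Lemma \ref{layers}(b). By Lemma
\ref{fibration} we may thus assume that $\phi(w,x)=x$ for $x\in E$.

Consider the family over $W_n(Y)\times W_r(E)$ whose fiber at $(w,z)$ is the set of
occupants of $w\vee z$. It has the placement $\Phi(w,z,x)=\phi(w\vee z,x)$. We deform
$\Phi$, keeping the occupants in $E$ fixed, until the places of the occupants of $w$ are
independent of $z$. Those outside $E$ then avoid all of $E$, and putting $z=0$ gives the
lemma.

Suppose that this has been done on a subcomplex $X'\subset X_n(Y)$ which contains all
occupants in $E$. Let $\xi$ be a new open cell with boundary in $X'$, lying over the open
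simplex $\beta$. For $w\in\beta$ let $\xi_w$ be its point over $w$, and put
$y_w(z)=\Phi(w,z,\xi_w)$. Let $U_w$ be the open $\delta(w)$-neighborhood of the image of
$y_w$, with the places of the points of $X'_w$ removed. Here $\delta>0$ is continuous and
tends to $0$ at $\partial\beta$.

Then $y_w\in O_r(E,U_w)$. By Lemma \ref{occupants}, the space $\cE_w$ of paths in
$O_r(E,U_w)$ from $y_w$ to a constant map is $(r+1)$-connected. The $\cE_w$ are cut out by
an open condition on $(w,\textup{path})$ from affine subspaces which vary continuously in
a Banach space. So Michael's theorem selects such a path continuously over $\beta$. As
$w$ tends to $\partial\beta$, the set $U_w$ shrinks to a point. Hence the paths extend
by the constant homotopy on $X'$. Lemma \ref{fibration} extends this deformation to the
whole family.
\end{proof}

\subsection{Thickenings}

Let $K$ be a PL subcomplex of a smooth $m$-manifold $H$, and let $M$ be a smooth
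$m$-manifold. For compact $L\subset K$ we have four simplicial sets of germs.
\begin{itemize}
\item $\emb(L)$ and $\imm(L)$ consist of the smooth embeddings and immersions in $M$ of
neighborhoods of $L$ in $H$.
\item $P(L)$ consists of the $n$-placements of neighborhoods of $L$ in $K$.
\item $P^{\loc}(L)$ is the colimit, as $\epsilon\to0$, of the placement spaces of the part
of $X_n(K)$ where the support of $w$ lies in a closed $\epsilon$-ball about a point of $L$.
\end{itemize}
The last two do not depend on $H$. The functors $P^{\loc}$ and $\imm$ are sheaves, and
their restriction maps between subpolyhedra are fibrations. This holds by Lemma
\ref{fibration} and by the covering homotopy theorem for immersions near polyhedra of
positive codimension \cite[\S2.2]{Gr}.

\begin{lem}\label{global}
If $\dim K\leq m-3$ and $n\geq m$, then
$\emb(K)\to P(K)\times^h_{P^{\loc}(K)}\imm(K)$ is onto on path components.
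\end{lem}
\begin{proof}
We check the hypotheses of Lemma \ref{compare}. Removing $j$ maximal simplices from $L$
removes $j$ disjoint handles of index at most $m-3$ from its regular neighborhood. By
\cite[Thm.~C]{GK}, the resulting cube of embedding spaces is $(3-m+j)$-cartesian. So
$\emb$ is $(n,0)$-excisive.

The cubes of $\imm$ and $P^{\loc}$ are cartesian for $j\geq2$. For $P$, choose compact
neighborhoods $N_J$ of the vertices of the cube which preserve unions and intersections.
If $j>n$, then $W_n(N_\emptyset)=\bigcup_iW_n(N_{\{i\}})$. So the cube of $P$ is a strict
limit cube, and it is cartesian by Lemma \ref{fibration}.

Let $|S|\leq n$. Clearly $\emb(S)\simeq\imm(S)\times^h_{M^S}\emb(S,M)$, and we need the
same formula for $P(S)$ and $P^{\loc}(S)$. Let $P'$ be defined like $P(S)$, but with
injectivity required only among the occupants near one and the same point of $S$. Fading
out the weights near the other points shows that $P'\simeq P^{\loc}(S)$. By Lemma
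\ref{fibration}, restriction $P'\to\textup{map}(X_n(S),M)\simeq M^S$ is a fibration. The
preimage of the open subset $P_n(S,M)\simeq\emb(S,M)$ is $P(S)$. This gives the formula.
\end{proof}

\section{An embedding criterion}\label{crit}

\subsection{The statement}

\begin{thm}\label{criterion}
Let $m\geq5$ and $\dim K\leq m-3$. Then $K$ has a PL embedding in $\R^m$ if and only if it
has an $m$-placement in $\R^m$.
\end{thm}

Put $n=m$ and fix $\phi\in P_n(K,\R^m)$. We call an embedding of a polyhedron in an
$m$-manifold \emph{tame} if its image is $1$-LCC, that is, if maps of $2$-disks can be
approximated by maps which miss the image. This is a local condition. It holds if the
image lies in a countable union of smooth submanifolds of codimension at least three. In
our dimensions, a tame embedding of a compact polyhedron is ambient isotopic to a PL
embedding \cite{BS}, \cite[Ch.~5]{DV}.

\begin{defi}
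A \emph{structure} on a compact subset $Z\subset K$ consists of a smooth $m$-manifold $H$,
a tame embedding $\iota$ of a neighborhood of $Z$ in $H$, a smooth immersion
$f:H\to\R^m$, and a path $\gamma$ in $P^{\loc}(Z)$ from $\phi$ to $f\iota$. Only the germs
along $Z$ matter.
\end{defi}

If $\iota$ is changed by an isotopy, we can adjust $\gamma$ and still have a structure.
Suppose that $K$ has a structure. We make $\iota$ PL and apply Lemma \ref{global}. This
embeds $K$ in $\R^m$, and by \cite{Bry} there is also a PL embedding.

We construct a structure on $K$ by attaching the dual cells of its simplices, in order of
decreasing dimension of the simplices. Each dual cell $D$ meets the union $Z$ of the
earlier ones in $\partial D$. So the following proposition proves Theorem \ref{criterion}.

\begin{prop}\label{extend}
If $Z$ has a structure, then so does $Z\cup D$.
\end{prop}

\subsection{The torus trick}

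\begin{proof}[Proof of Proposition \ref{extend}]
Let $D$ be dual to an $a$-simplex with link $L$. If $L$ is empty, then $D$ is a point and
Lemma \ref{layers}(b) applies. Otherwise a neighborhood of $D$ is the product of $\R^a$
with the open cone on $L$. We call $\R^a\times\{\textup{apex}\}$ the \emph{edge}. Put
$\HH=\R^a\times(0,\infty)$ and $c=m-a-1$, so that $\dim L\leq c-3$. The complement of the
edge is $L\times\HH$, and likewise $\R^m\setminus\R^a=S^c\times\HH$. The cell $D$ is the
part of the cone over $0\in\R^a$ which is bounded by $\partial D=L\times\{v_1\}$, where
$v_1=(0,1)$.

\smallskip
\emph{Step 1: making the thickening a product.} Make $\iota$ PL on $L\times O$, for a
small cube $O$ about $v_1$. Extend the projection $L\times O\to O$ to a PL map on a
neighborhood in $H$. Over a small cube $O'$ in general position, this map is a trivial
bundle of pairs with fiber $(H',L)$, where $H'$ is a PL $c$-manifold. An isotopy of $K$
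supported in $L\times O$ moves $v_1$ into $O'$ and makes the two trivializations of
$L\times O'$ agree near that point. The product structure theorem \cite{HM} makes the
smooth structure on $H'\times O'$ a product after an isotopy, which we cut off using
\cite{EK}. So we may assume that near $\partial D$ we have $H=H'\times\HH$ and
$\iota=\iota'\times\id$, with $H'$ smooth and $\iota'$ PL.

The data now give a point $(\phi,f,\gamma)$ of
\[
\mathcal X=P^{\loc}(D)\times^h_{P^{\loc}(\partial D)}\imm(\partial D).
\]
In Steps 2--5 we join it to a point $(e,\tilde e,\textup{const})$, where $e$ is a tame
embedding near $D$ and $\tilde e$ is a smooth embedding with $e=\tilde e\iota$ near
$\partial D$. Whenever we deform $\phi$, we carry $\gamma$ along.

\smallskip
\emph{Step 2: bounded displacement.} Apply Lemma \ref{pushoff} to a compact neighborhood
$Y$ of $D$. On a smaller compact neighborhood $Y'$ of the origin, $\phi$ is then the
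identity on the edge and sends all other occupants to $S^c\times\HH$.

Identify the one-point compactification of $\overline{\HH}$ with a closed unit ball.
Consider the pairs $(v,v')$, where $v$ is the ball coordinate of an occupant in $Y'$ and
$v'$ is that of its place. They form a compact set, and $v=v'$ if either point is on the
boundary sphere. So we can choose radii $0=r_0<r_1<\cdots\to1$ with two properties. If one
of $|v|,|v'|$ is at most $r_i$, then both are at most $r_{i+1}$. If both are at least
$r_i$, with $i\geq1$, then the angle between $v$ and $v'$ is at most $1/i$.

Identify $\HH$ with $V=\R^{a+1}$ by a radial diffeomorphism which takes radius $r_i$ to
radius $i$. Now $\phi$ is \emph{bounded}: it moves the $V$-coordinate by less than some
$R/2$. Conversely, sequences at bounded distance in $V$ have the same limits on the edge.

Choose a convex cone $V_0\subset V$ such that $L\times V_0$, together with the edge,
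contains a neighborhood of the origin, and such that the $4nR$-neighborhood of
$L\times V_0$ lies in $Y'$. Precomposition with a dilation of the source deforms $\phi$
and preserves the product form of Step 1. So we may assume that $D$ lies inside this
neighborhood of the origin. We still write $\partial D=L\times\{v_1\}$.

\smallskip
\emph{Step 3: clusters.} Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on
$[0,R]$ and to $0$ on $[2R,\infty)$. Let $d$ denote the distance of $V$-coordinates. For an
occupant $x$ of $w$, define its \emph{cluster} $w^x\leq w$ by
\[
w^x(y)=\max_{x=y_0,\dots,y_p=y}\ \min_i\ \min\{w(y_i),\chi(d(y_{i-1},y_i))\},
\]
where points of the edge are ignored. The cluster is continuous in $(w,x)$ and is supported
within $2nR$ of $x$. Two occupants at distance at most $R$ have the same cluster. Two
occupants at greater distance cannot collide under moves shorter than $R/2$. Hence
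$\phi(w^x\vee uw,x)$, for $u\in[0,1]$, is a homotopy of placements between
$\phi(w^x,x)$ and $\phi$. It is constant on the configurations of small diameter near
$\partial D$.

The same construction applies, with a larger $R$, to any uniformly bounded homotopy of
placements of $L\times V_0$ in $S^c\times V$. The result extends continuously over the
edge by the identity, since clusters ignore distant points. Embeddings are left
unchanged. So from now on it suffices to deform $\phi$ through uniformly bounded
placements of $L\times V_0$.

\smallskip
\emph{Step 4: passing to the torus.} Let $V$ act by translations. With
$p=\mu(w^x)-v_1$, put
\begin{equation}\label{furl}
\phi_u(w,x)=\phi(w^x-up,\,x-up)+up,\qquad u\in[0,1].
\end{equation}
This is defined by the choice of $V_0$. It moves points by less than $R/2$, so it is a
homotopy of placements as in Step 3. The placement $\phi_1$ commutes with translations, is
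defined on all of $L\times V$, and depends only on clusters.

Let $T=V/\Gamma$, where $\Gamma$ is a cubical lattice of side greater than $4nR$. Let
$\hat w$ be the maximum of the $\Gamma$-translates of $w$. The clusters of $\hat w$ have at
most $n$ points. Thus $\phi_1(\hat w,x)$ is defined, and it is the lift of an $n$-placement
$\bar\phi$ of $L\times T$ in $S^c\times T$. The bounded homotopy
$\phi_1(w\vee u\hat w,x)$ joins $\phi_1$ to this lift.

Next we move $(f,\gamma)$ to the torus. Taking the underlying map
$\partial D\to\R^m$ is a fibration on $P^{\loc}(\partial D)$. By Smale--Hirsch theory the
same holds for $\imm(\partial D)$, after replacing immersions by bundle maps. We can
therefore deform $(f,\gamma)$ so that it takes values in the open subset $S^c\times V$.
Since $\dim L<c$, the derivative of $f$ destabilizes over $L$. So $f$ is regularly
homotopic to $f'\times\id$, for an immersion $f'$ in $S^c$ of a neighborhood of $L$ in
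$H'$. Both ends of $\gamma$ now commute with translations. Formula \eqref{furl} deforms
$\gamma$, relative to its ends, to a path which commutes with translations. This path
descends to $P^{\loc}(L\times T)$.

\smallskip
\emph{Step 5: the embedding.} Apply Lemma \ref{global} to $L\times T\subset H'\times T$ and
$M=S^c\times T$. It joins $(\bar\phi,f'\times\id,\gamma)$ to a smooth embedding of a
neighborhood of $L\times T$. Lift this path to the $\Gamma$-coverings. By compactness, the
lifted placements are uniformly bounded. They end at an embedding
$\tilde e\circ(\iota'\times\id)$, where $\tilde e$ is a smooth embedding in $S^c\times V$.
Extend it by the identity on the edge to get $e$. This embedding is tame, as its image is
a countable union of smooth simplices of codimension at least three. By Step 3 we have
the required path in $\mathcal X$.

\smallskip
\emph{Step 6: gluing.} Glue a neighborhood of $\iota(Z)$ in $H$ to a neighborhood of
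$e(D)$ in $\R^m$ by means of $\tilde e$. The embeddings $\iota$ and $e$ combine to a tame
embedding near $Z\cup D$. The path in $\mathcal X$ gives a structure on $D$, with the
identity as its immersion. It also gives a homotopy between the restrictions to
$\partial D$ of the structures on $D$ and $Z$. By the covering homotopy property of
$P^{\loc}$, and that of $\imm$ on a collar of $\partial D$, we can deform the structure on
$D$ until the two agree near $\partial D$.
\end{proof}

\section{Complexes described by equations}\label{eqs}

We fix $m\geq5$ and $\kappa\leq m-3$, and prove Theorem \ref{equations}.

\subsection{A finite lifting problem}

Let $C$ be the cone on $K$. Over $B=C^N$ there is the family $X\subset B\times K$ whose
fiber at $(x_1,\dots,x_N)$ is $\{x_1,\dots,x_N\}\cap K$.

\begin{lem}\label{boundedN}
There is an $N$, depending only on $(\kappa,m)$, such that $K$ embeds in $\R^m$ if and only
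if $X$ has a placement in $\R^m$.
\end{lem}
\begin{proof}
An embedding gives a placement. For the converse, each cell of $X_m([0,1])$ is the graph
of a function on a simplex of $W_m([0,1])$. Extending these functions, we get
$\rho_1,\dots,\rho_{N_1}:W_m([0,1])\to[0,1]$ such that every occupant of $w$ is one of the
$\rho_i(w)$. Embed $K$ in $[0,1]^{2\kappa+1}$ and extend the identity of $K$ to a map from
that cube to $C$. Apply the $\rho_i$ to the coordinate projections of a configuration in
all possible ways. With $N=N_1^{2\kappa+1}$, we obtain $\rho:W_m(K)\to C^N$ such that every
occupant of $w$ is a coordinate of $\rho(w)$. A placement of $X$ pulls back along $\rho$ to
an $m$-placement of $K$. Now use Theorem \ref{criterion}.
\end{proof}

Order the vertices of $C$ and give $B$ the ordered product triangulation. Its size is
polynomial in that of $K$. Over the interior of a simplex $\beta$, the family $X$ has a
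constant fiber $X_\beta$, which we number as $\{1,\dots,j\}$ with $0\leq j\leq N$. A face
$\beta'\subset\beta$ gives a map $X_\beta\to X_{\beta'}$. So a chain of simplices
$\beta_0\supsetneq\dots\supsetneq\beta_r$ gives a \emph{flag}
$\bs=(S_0\to\dots\to S_r)$ of such sets.

Let $\cJ$ be the category of all flags with $|S_i|\leq N$ and $r\leq N(\kappa+1)$. Its
morphisms omit some, but not all, of the terms. It is finite and does not depend on $K$.
Let $\cD(\bs)$ be the space of systems of round open disks $D_{i,s}$ in the unit disk of
$\R^m$, for $s\in S_i$, such that the disks for each fixed $i$ are disjoint and $D_{i,s}$
lies in the disk indexed by the image of $s$. This defines a functor $\cD$ from $\cJ$ to
spaces. Each $\cD(\bs)$ is a product of spaces of the little $m$-disks operad, so it is
simply connected and of finite type. The maps are projections and operad compositions,
with the nullary operation allowed.

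\begin{lem}\label{lifting}
The space $\Pl(X,\R^m)$ is weakly equivalent to the homotopy limit of $\cD(\bs)$ over the
chains of simplices of $B$.
\end{lem}
\begin{proof}
Over the barycentric simplex of a chain, $X$ restricts to a family $X_\bs\to\Delta^r$ which
depends only on the flag. Its fiber at $t$ is $S_i$, where $i$ is the first index with
$t_i>0$. The space $\Pl(X,\R^m)$ is the limit of the $\Pl(X_\bs,\R^m)$, and by Lemma
\ref{fibration} it is their homotopy limit.

Given a system of disks, place $s\in S_i$ at $\sum_{j\geq i}t_jc_j$, where $c_j$ is the
center of the disk indexed by the image of $s$ in $S_j$. By convexity of the disks, this is
a placement. So we have a natural map $\cD(\bs)\to\Pl(X_\bs,\R^m)$. It is a weak
equivalence by induction on $r$; compare \cite[\S3]{BW1}. Indeed, both sides fiber up to
homotopy over $\emb(S_r,\R^m)$. A fiber on the right consists of paths of placements for
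$S_0\to\dots\to S_{r-1}$ which converge to a given configuration. By shrinking and the
Alexander trick, it is equivalent to the product, over $s\in S_r$, of the placement spaces
in a disk of the parts of this flag above $s$. The fiber on the left is the corresponding
product of spaces of disks.
\end{proof}

\subsection{Numerical models}

A simplicial set $Z$ is \emph{numerical} if $Z_q=\Z^{r_q}$ with $r_q$ finite, and the
simplicial operators are polynomial maps with rational coefficients. Numerical maps and
cochains are defined by the same condition. Call $Z$ \emph{good} if its numerical cochains
compute $H^*(Z;\Z)$. We use two facts from \cite{Ek}.
\begin{itemize}
\item A connected simplicial abelian group which is degreewise free of finite rank is good.
\item A principal twisted product with such a fiber, a simply connected good base and a
numerical twisting function is good.
\end{itemize}
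The first follows from the case of $K(\Z,1)$ by products and bar constructions. The second
follows by comparing Serre spectral sequences.

\begin{lem}\label{numerical}
The diagram $\cD$ is weakly equivalent to a Reedy fibrant $\cJ$-diagram $Z$ of good
numerical simplicial sets and numerical maps. Its diagram $A$ of cosimplicial
$\Q$-algebras of polynomial functions is cofibrant.
\end{lem}

Here cosimplicial commutative $\Q$-algebras have the model structure of \cite{To}: weak
equivalences are quasi-isomorphisms and fibrations are surjections. For diagrams, both
notions are objectwise.

\begin{proof}
We build $Z$ along the Postnikov tower of $\cD$, starting from a point. Suppose that $Z'$
models the $(i-1)$-st stage, and let $\pi=\pi_i\cD$. Resolve $\pi$, placed in degree $i+1$,
by a two-term complex $F$ of diagrams of finitely generated free abelian groups. Form the
normalized cobar construction
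\[
F'(\bs)=\prod_{\bs\to\bs_0\to\dots\to\bs_p}F(\bs_p)[-p],
\]
where the arrows after the first are not identities. Then $p$ is at most a constant $\ell$.
Let $G$ be the diagram of simplicial abelian groups which corresponds to
$\tau_{\geq0}F'$. It is a Reedy fibrant model of $K(\pi,i+1)$. It is degreewise free of
finite rank, and zero in degrees at most $i-\ell$.

Natural maps $Z'\to G$ are the cocycles of degree zero in the total complex
\[
\prod_{\bs_0\to\dots\to\bs_p}\textup{Hom}\big(C_*Z'(\bs_0),F(\bs_p)\big)[-p].
\]
Since $Z'$ is good, filtering by $p$ shows that the numerical subcomplex has the same
cohomology. So the $k$-invariant is represented by a numerical map $Z'\to G$.

The next stage is $Z'\times_GPG$, where $PG$ is the based path space. The map $PG\to G$ is
a Reedy fibration and, for each flag, a degreewise split surjection. So the new stage is
Reedy fibrant, numerical and good. The tower is eventually constant in each simplicial
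degree, and $Z$ is its limit.

Each step changes the algebra of polynomial functions by a pushout along
$\textup{Sym}(G_\Q^\vee)\to\textup{Sym}(PG_\Q^\vee)$. The dual of a Reedy fibration of
simplicial vector spaces is a Reedy cofibration, and $\textup{Sym}$ preserves cofibrations.
Hence $A$ is cofibrant.
\end{proof}

Write $Z(\bs)_0=\Z^{r(\bs)}$. For each chain $\boldsymbol\beta$ of simplices of $B$, with
flag $\bs$, take a vector $z_{\boldsymbol\beta}$ of $r(\bs)$ unknowns. Let $\Sigma_K$ be the
system
\[
\partial_j(z_{\boldsymbol\beta})=z_{\partial_j\boldsymbol\beta},
\]
where $\partial_j$ omits the $j$-th term. The polynomial maps $\partial_j$ come from a fixed
finite list, so $\Sigma_K$ can be written down in polynomial time.

The subchains of a chain correspond bijectively to the morphisms out of its flag. So $Z$
pulls back to a Reedy fibrant diagram on the chains, whose limit is its homotopy limit. The
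integer solutions of $\Sigma_K$ are the vertices of this limit. By Lemmas \ref{boundedN} and
\ref{lifting}, conditions (1) and (2) of Theorem \ref{equations} are equivalent.

\subsection{Clearing denominators}

\begin{lem}\label{contraction}
There are polynomial maps $\psi_\bs:\Q\times\Q^{r(\bs)}\to\Q^{r(\bs)}$, natural in
$\bs\in\cJ$, such that $\psi_\bs(1,z)=z$ and $\psi_\bs(0,z)$ is a constant $o_\bs$.
\end{lem}
\begin{proof}
The little $m$-disks operad, including its nullary operation, is formal over $\Q$: its
Sullivan model, as a Hopf $\Lambda$-cooperad, is weakly equivalent to its cohomology
\cite{FW}. Taking tensor products, we see that the diagram of Sullivan algebras of $\cD$ is
weakly equivalent to $H^*(\cD;\Q)$. We pass to cosimplicial algebras by denormalization
\cite[Part II, Ch.~6--7]{Fr}, and write $\mathcal H$ for the image of $H^*(\cD;\Q)$. Since
$Z$ is good and $A$ is cofibrant, there is a weak equivalence $\alpha:A\to\mathcal H$.

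Multiplication by $\lambda^i$ on $H^i$ defines a map $\mathcal H\to\mathcal H[\lambda]$. It
is the identity at $\lambda=1$, and at $\lambda=0$ it factors through an augmentation
$\mathcal H\to\Q$. Let $\varepsilon$ be the composite $A\to\mathcal H\to\Q\to A$. Transporting
along $\alpha$, we get $\psi:A\to A[\lambda]$ whose values at $\lambda=0$ and $\lambda=1$ are
homotopic to $\varepsilon$ and $\id$. Evaluation at these two points,
$A[\lambda]\to A\times A$, is surjective and hence a fibration. By homotopy lifting, we can
arrange that the two values are equal to $\varepsilon$ and $\id$. In cosimplicial degree zero
this is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equations}]
Let $\Pi$ be the finite set of primes which divide a denominator of some $o_\bs$. It remains
to show that (3) implies (2). Let $z$ be a solution of $\Sigma_K$ in $\Z_{(\Pi)}$. By
naturality, $z(\lambda)=\psi(\lambda,z)$ is a rational solution for every $\lambda\in\Q$. Its
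entries are polynomials in $\lambda$ with a common denominator $\prod p^{e_p}$. Choose an
integer $\lambda$ with
\[
\lambda\equiv1\pmod{p^{e_p}}\ \text{ for }p\in\Pi,\qquad
\lambda\equiv0\pmod{p^{e_p}}\ \text{ for }p\notin\Pi.
\]
For $p\in\Pi$, both $z(1)=z$ and $z(\lambda)-z(1)$ are $p$-integral. For $p\notin\Pi$, both
$z(0)$ and $z(\lambda)-z(0)$ are $p$-integral. So $z(\lambda)$ is an integer solution.
\end{proof}

\section{Equations described by complexes}\label{hard}

Assume now that $m-\kappa\geq3$ and $2m<3\kappa+3$. With $l=m-\kappa-1$, this means that
$l\geq2$ and $\kappa\geq2l$. In particular $m\geq7$.

For each prime $p$, the ring $\Z_{(p)}$ is Diophantine over $\Q$. This goes back to
J.~Robinson \cite{Ro}; see \cite[Ch.~4]{Sh}. So condition (3) of Theorem \ref{equations} is
the solvability over $\Q$ of a system of polynomial size, and a sum of squares turns this
system into one equation. Thus $\EMBED(\kappa,m)$ reduces to $\HT$. It remains to give the
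opposite reduction.

\subsection{A complex with linked spheres}

The following complex is due to Segal and Spie\.z \cite{SS}. On the vertex set
$\{0,\dots,m+2\}$, let $\Delta$ consist of the sets which contain $0$ and have at most $l+2$
elements, together with the sets which do not contain $0$ and have at most $\kappa+1$
elements. Choose a face $\sigma\ni0$ with $l+2$ elements and let $\tau$ be its complement. Put
$F_0=\Delta\setminus\op(\sigma)$. This is a subcomplex of
$\partial\sigma*\partial\tau=S^m$, and it contains the $l$-sphere $\partial\sigma$ and the
$\kappa$-sphere $\partial\tau$.

\begin{lem}\label{linked}
In every PL embedding of $F_0$ in $\R^m$, the spheres $\partial\sigma$ and $\partial\tau$ have
nonzero linking number.
\end{lem}
\begin{proof}
Otherwise the embedding extends over $\sigma$ by a map which misses $\partial\tau$, by the
Hurewicz theorem. Then disjoint faces of $\Delta$ have disjoint images. But exactly one set of
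each complementary pair is a face of $\Delta$, so the deleted join of $\Delta$ is an
$(m+1)$-sphere. This contradicts the Borsuk--Ulam theorem \cite[\S5.6]{Ma}.
\end{proof}

Let $F=F_0\cup(\partial\sigma*p)\subset S^m$, where $p$ is an interior point of a
$\kappa$-face of $\partial\tau$. The cone to a second such point gives a collar on
$\partial\sigma$ which otherwise misses $F$. It ends at a parallel copy of $\partial\sigma$
in $S^m\setminus F$.

\subsection{The construction}

Given a polynomial, homogenize it with a variable $y_0$ and add the equation
$y_0=1+y_1^2+\dots+y_4^2$ in four new variables. Break the result into a system $\Sigma$ of
equations of the forms $x=1$, $x+y=z$ and $xy=z$. This takes polynomial time. If the
polynomial has a rational zero, then $\Sigma$ has an \emph{integer} solution, by the four
squares theorem. If $\Sigma$ has a \emph{rational} solution, then $y_0\neq0$ and the
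polynomial has a rational zero.

Let $g=1$ if $l$ is even and $g=2$ if $l$ is odd. We start from $g$ disjoint copies $F_i$ of
$F$, and call their spheres $\partial\sigma_i$ the \emph{constants} $e_i$. We add disjoint
oriented $l$-spheres as unknowns. A linear relation among a bounded number of disjoint
$l$-spheres is imposed by attaching to them an $(l+1)$-sphere with holes. We use extra unknowns
for repeated terms and for sums.

If $l$ is even, there is one unknown for each variable of $\Sigma$. The equations $x=1$ and
$x+y=z$ become the linear relations $x=e_1$ and $x+y=z$. For $xy=z$ we add a copy of
$Q=(S^l\times S^l)\#\overline{(S^l\times S^l)}$, and equate its four standard $l$-spheres with
$x,y,z,e_1$.

If $l$ is odd, we impose a relation $u\parallel v$ by adding a copy of $Q=S^l\times S^l$ and
equating its two standard spheres with $u$ and $2v$. For each variable $x$ we take two
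unknowns $x',x''$, subject to
\[
x'\parallel e_1,\qquad x''\parallel e_2,\qquad x'+x''\parallel e_1+e_2.
\]
The three kinds of equations become $x'=e_1$, then $x'+y'=z'$, and finally
$e_1+x''\parallel y'+z''$.

This gives a complex $K_\Sigma$ of dimension $\kappa$ and of size linear in that of $\Sigma$.
The next two lemmas complete the proof of Theorem \ref{main}.

\begin{lem}
If $K_\Sigma$ embeds in $\R^m$, then $\Sigma$ has a rational solution.
\end{lem}
\begin{proof}
Linking numbers with the spheres $\partial\tau_i$ give classes $\alpha_i$ in degree $l$ on
$S^m\setminus\bigcup\partial\tau_i$. They assign to each of our $l$-spheres a vector in $\Z^g$,
and these vectors satisfy the linear relations. The constants form a basis of $\Q^g$. Indeed,
$e_i$ links $\partial\tau_i$ by Lemma \ref{linked}, and it bounds a disk in $F_i$, which misses
the other copy.

By Alexander duality, the complement has no cohomology in degree $2l$. So the products
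$\alpha_i\alpha_j$ vanish on every $Q$. For even $l$ this says that $xy=ze_1$, and division by
$e_1$ gives a solution of $\Sigma$. For odd $l$ it says that $\det(u,v)=0$ whenever
$u\parallel v$ was imposed. Hence $x'=xe_1$ and $x''=xe_2$ for a rational number $x$, and these
numbers solve $\Sigma$.
\end{proof}

\begin{lem}
If $\Sigma$ has an integer solution, then $K_\Sigma$ embeds in $\R^m$.
\end{lem}
\begin{proof}
Embed the $F_i$ in the standard way in disjoint balls, and let $U$ be their complement. Regard
$e_i$ as the class in $H_l(U)$ of the parallel copy of $\partial\sigma_i$. The solution assigns
to each of our $l$-spheres an integer combination of the $e_i$, and the linear relations hold.
Since $U$ is $(l-1)$-connected, we can embed the unknowns in $U$ so that they represent these
classes.

For each $Q$, the classes assigned to its standard spheres are integer multiples of a single
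class. Represent this class by a smoothly embedded $l$-sphere in $U$. Its tubular neighborhood
is $S^l\times D^{\kappa+1}$, and we choose these tubes disjoint from each other and from the
other spheres and collars. There is a map $h:Q\to S^l$ which has the required degrees on the
standard spheres. Indeed, the obstruction is a multiple of the Whitehead square
$[\id,\id]$. The coefficient is $xy-z=0$ if $l$ is even. It is even if $l$ is odd, and then
$2[\id,\id]=0$. Since $Q$ embeds in $D^{2l+1}\subset D^{\kappa+1}$, the graph of $h$ embeds $Q$
in its tube.

Let $U'$ be the complement in $U$ of all the $Q$. It is $(l-1)$-connected. Push the standard
spheres of each $Q$ into $U'$ along normal fields. If $\kappa>2l$, then $H_l(U')=H_l(U)$. If
$\kappa=2l$, then a class in $H_l(U')$ is determined by its image in $H_l(U)$ and its linking
numbers with the $Q$. Each $Q$ bounds in its tube, so it does not link any sphere outside the
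tube. Its normal bundle has rank $l+1$ and is trivial over the standard spheres. By twisting the
normal fields, we arrange that it does not link its own pushed-off spheres either.

In both cases the linear relations now hold in $H_l(U')=\pi_l(U')$. So the spheres with holes
can be mapped with their interiors in $U'$. They have dimension $l+1$, and
$2(l+1)<3l+1\leq m$. General position makes the resulting map of $K_\Sigma$ an embedding.
\end{proof}

\end{document}
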